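\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\core}{\mathcal{C}}
\newcommand{\Ric}{\mathcal{R}ic}
\newcommand{\Rat}{\mathrm{Rat}}

\begin{document}

\title[Monopoles and rational maps]{Monopoles and rational maps on $3$-manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the moduli spaces of finite energy $\rm SU(2)$ monopoles on every complete Riemannian $3$-manifold with nonnegative Ricci curvature and maximal volume growth. For each charge $k\geqslant1$ and each mass $m>0$, the framed moduli space is a smooth manifold diffeomorphic to the space of based rational maps of degree $k$ of the Riemann sphere. This extends Donaldson's theorem from flat $\R^3$ to metrics for which no twistor or Nahm description is available, and it requires no symmetry, no upper curvature bound and no conical end. The proof increases the mass along flows which gather any compact family of monopoles into a family of Euclidean ones. With no sign condition on the curvature, we obtain the same classification at large mass for every asymptotically Euclidean metric on $\R^3$.
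\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $(X^3,g)$ be a complete, connected, oriented and noncompact Riemannian $3$-manifold. A \emph{configuration} $c=(A,\Phi)$ consists of a smooth connection on the trivial $\rm SU(2)$-bundle over $X$ and a smooth section of its adjoint bundle. In this paper a \emph{monopole} is a finite energy solution of the Bogomolnyi equation:
\begin{equation}\label{eq:bog}
F_A=\ast\nabla_A\Phi,\qquad \int_X|F_A|^2<\infty .
\end{equation}
It has \emph{mass} $m>0$ and \emph{charge} $k$ if $|\Phi|\to m$ at infinity and $\int_X|F_A|^2=4\pi mk$. We write $\M_{k,m}(X)$ for the set of such monopoles modulo all gauge transformations, with the topology of smooth convergence on compact sets.

On flat $\R^3$ the theory has two layers. The analytic one, due to Jaffe--Taubes \cite{JT80} and Groisser \cite{Gro84}, shows that finite energy forces a well defined mass, an integral charge and a Coulomb field at infinity. The second layer is the classification. Let $\Rat_k$ be the space of rational maps $f$ of degree $k$ with $f(\infty)=0$, on which $\rm U(1)$ acts freely by multiplication. Donaldson's theorem \cite{Don84} identifies the framed moduli space with $\Rat_k$, and gives a diffeomorphism
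\begin{equation}\label{eq:donaldson}
\M_{k,m}(\R^3)\cong\Rat_k/{\rm U}(1);
\end{equation}
see also \cite{Hur85}, \cite[Chapter 2]{AH88} and \cite{Nak93}. The proofs of this theorem, and of its versions for other groups \cite{Jar98} and for hyperbolic space \cite{Ati87}, use the integrability of \eqref{eq:bog} in constant curvature.

Monopoles on curved manifolds with a Euclidean end were first studied by Floer \cite{Flo95a,Flo95b} and Ernst \cite{Ern95}. On asymptotically conical (AC) manifolds, Kottke \cite{Kot15} computed the virtual dimension of the moduli space, and Oliveira \cite{Oli16} constructed an open subset of it by gluing. Oliveira also classified the spherically symmetric solutions for spherically symmetric metrics \cite{Oli14}. Sequences with mass tending to infinity were analyzed by Fadel--Oliveira \cite{FO19} and Fadel \cite{Fad26}. Our starting point is Fadel's paper \cite{Fad23}. It establishes the first layer of the theory on AC manifolds, and the existence of the mass on all complete $3$-manifolds with nonnegative Ricci curvature and maximal volume growth.

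These works describe individual solutions, pieces of the moduli space, or limits. Here we establish the second layer. We know of no earlier determination of a whole moduli space of charge $k\geqslant2$ for a non-flat metric in these classes.

\subsection{Main results}
Recall that $X$ has \emph{maximal volume growth} if $\mathrm{Vol}\,B(x,s)\geqslant vs^3$ for some $v>0$ and all $x\in X$, $s>0$. To define framings, note that outside a compact set the orthogonal complement $\Phi^\perp$ is an oriented plane bundle with a connection. Fix a proper ray in $X$. A \emph{framing} is a parallel unit section of $\Phi^\perp$ along the tail of this ray. Framed monopoles form a circle bundle $\widetilde\M_{k,m}(X)\to\M_{k,m}(X)$, whose local trivializations are given by evaluation at a distant point of the ray.

\begin{theorem}[Classification of monopoles]\label{thm:main}
Let $(X^3,g)$ be complete, with $\Ric_g\geqslant0$ and maximal volume growth. For every integer $k\geqslant1$ and every $m>0$ the following hold.
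\begin{itemize}
\item[(i)] $\M_{k,m}(X)$ is a smooth manifold, and its $L^2$ metric is complete.
\item[(ii)] $\M_{k,m}(X)$ is diffeomorphic to $\Rat_k/{\rm U}(1)$.
\item[(iii)] $\widetilde\M_{k,m}(X)$ is diffeomorphic to $\Rat_k$.
\end{itemize}
\end{theorem}

The theorem applies in particular to every AC $3$-manifold with $\Ric_g\geqslant0$. Combining it with the known topology of $\Rat_k$ \cite{Seg79,AH88} gives the following.

\begin{corollary}[Topology of the moduli spaces]
In the setting of Theorem \ref{thm:main}, monopoles of every charge $k\geqslant1$ and every mass $m>0$ exist, and $\M_{k,m}(X)$ is connected of dimension $4k-1$. Moreover
\[
\pi_1(\M_{k,m}(X))\cong\mathbb{Z}/k,\qquad \pi_i(\M_{k,m}(X))\cong\pi_{i+2}(\mathbb{S}^2)\quad\text{for }2\leqslant i<k .
\]
The space $\M_{1,m}(X)$ is diffeomorphic to $\R^3$, and $\M_{2,m}(X)$ to the product of $\R^3$ with the Atiyah--Hitchin manifold.
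\end{corollary}

For large mass the sign of the curvature can be dispensed with. We use the definition of AC manifolds in \cite[\S1.1]{Fad23}.

\begin{theorem}[Large mass]\label{thm:AC}
Let $(X^3,g)$ be an AC manifold diffeomorphic to $\R^3$. Suppose that the first positive eigenvalue of the Laplacian of its link satisfies $\lambda_1>3/4$, as it does when $g$ is asymptotically Euclidean. Then for each $k\geqslant1$ there is $m_0$ such that the conclusions of Theorem \ref{thm:main} hold for all $m\geqslant m_0$.
\end{theorem}

\begin{remark}
Some assumption on the volume growth is necessary in Theorem \ref{thm:main}. Indeed, $|\Phi|^2$ is a bounded nonconstant subharmonic function, so $\M_{k,m}(X)$ is empty when $X$ is parabolic. We do not treat nonparabolic manifolds whose volume growth is less than maximal. The diffeomorphisms we construct depend on choices, and we do not claim that they preserve any metric or complex structure.
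\end{remark}

\begin{remark}
Several of our tools are classical. The homogeneous Sobolev norms of \S\ref{sec:manifold}, and their use together with the splitting along $\Phi$, come from Taubes \cite{Tau82,Tau83,Tau85} and Floer \cite{Flo95a}. The role of the Ricci curvature in the Weitzenb\"ock formula for the obstruction space is well known; cf. \cite{Kot15,Oli16}. The form $\omega$ of \S\ref{subsec:density} is 't Hooft's electromagnetic tensor \cite{tH74}, and the last step of the proof is a monotone union argument in the spirit of \cite{Bro61}. The main new ingredient is Proposition \ref{prop:flow}.
\end{remark}

\subsection{Organization}
We regard the mass as a deformation parameter. Section \ref{sec:apriori} contains estimates which are uniform over all monopoles of a given charge. In Section \ref{sec:manifold} we show that the union of the moduli spaces over all masses is a manifold on which the mass is a submersion. In Section \ref{sec:large} we show that the monopoles of large mass $m$ which are concentrated within distance $O(1/m)$ of a point $o$ form a copy of an open subset of the Euclidean moduli space.

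The difficulty is that the moduli spaces are noncompact, so that most monopoles of large mass are not of this kind. Section \ref{sec:flow} deals with this. We lift the increase of the mass to a flow which at the same time moves the monopoles towards $o$. Near $o$ the two effects together approximate a Euclidean dilation, which is an exact symmetry of \eqref{eq:bog}. The error turns out to be integrable in $\log m$, and therefore every trajectory ends up in the region of Section \ref{sec:large}. In this way we never need to describe the ends of the moduli space.

\subsection{Notations and conventions}
We use the inner product $-2\,\mathrm{tr}(ab)$ on $\mathfrak{su}(2)$ and the Laplacian $\Delta=d^\ast d$. We write $F=F_A$ and $\|\cdot\|_p=\|\cdot\|_{L^p(X)}$. Until \S\ref{subsec:AC}, $X$ is as in Theorem \ref{thm:main}; this includes flat $\R^3$. Unless stated otherwise, the constant in $\lesssim$ depends only on $v$ and on an upper bound for the charge, so it is unaffected by rescaling $g$.

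If $(A,\Phi)$ is a monopole of mass $m$ on $(X,g)$, then $(A,\Phi/m)$ is a monopole of mass one and of the same charge on $(X,m^2g)$. We call this the \emph{unit mass scale}.

By \cite{SY82,Zhu93,Liu13}, $X$ is diffeomorphic to $\R^3$. We fix $o\in X$ and global oriented coordinates $x:X\to\R^3$ which are normal coordinates on a ball $B(o,r_0)$, and we put $r=d(o,\cdot)$. The \emph{blow-up} of a monopole of mass $m$ is the pullback of $(A,\Phi/m)$ under $x\mapsto x/m$. It is a monopole of mass one for a metric $g_m$ isometric to $m^2g$. As $m\to\infty$, $g_m$ converges in $C^\infty_{\rm loc}$ to the flat metric.

\section{A priori estimates and the charge density}\label{sec:apriori}

The purpose of this section is to control the position of a monopole by integrals whose variation is easy to estimate.

\subsection{Curvature bounds and the core}
We use the following standard properties of $X$; see \cite[\S2]{Fad23} and \cite{Li12}.
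\begin{itemize}
\item[(G1)] $\mathrm{Vol}\,B(x,s)$ is comparable to $s^3$. One has $\|f\|_6\lesssim\|df\|_2$ for $f\in C_c^\infty(X)$, and $\|f\|_\infty\lesssim\|f\|_6+\|df\|_6$.
\item[(G2)] The Green's function satisfies $0<G(x,y)\lesssim d(x,y)^{-1}$.
\item[(G3)] If $u\geqslant0$ and $\Delta u\lesssim s^{-2}u$ on $B(x,s)$, with $s\leqslant1$, then $u(x)\lesssim s^{-3}\int_{B(x,s)}u$.
\item[(G4)] If $df\in L^2$, then $f$ differs by a constant from a function in $L^6$.
\end{itemize}
By (G1), the usual cut-off functions $\chi$ of large balls satisfy $\|d\chi\|_3\lesssim1$. Hence a section in $L^6$ with covariant derivative in $L^2$ can be approximated in these norms by compactly supported sections. By Kato's inequality it satisfies the Sobolev inequality.

We also use the following result of Fadel \cite[Theorem 1.1, Remark 1.3 and \S3.1]{Fad23}. For every monopole on $X$ there is $m\geqslant0$ such that $m-|\Phi|\in L^6$, $|\Phi|\to m$ uniformly at infinity, and
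\begin{equation}\label{eq:w}
w:=m^2-|\Phi|^2=2\int_XG(\cdot,y)|F|^2(y)\,dy .
\end{equation}
For $m>0$ we call the compact set $\core=\{|\Phi|\leqslant m/2\}$ the \emph{core}.

\begin{lemma}\label{lem:apriori}
There are constants $R_0,\varepsilon_0>0$ such that monopoles of mass one satisfy:
\begin{itemize}
\item[(i)] $\|F\|_\infty+\|w\|_4+\mathrm{Vol}(\core)\lesssim1$;
\item[(ii)] $\int_{B(x,R_0)}|F|^2>\varepsilon_0$ for every $x\in\core$;
\item[(iii)] $\int_U|\nabla_AF|^2\lesssim\int_{\{d(\cdot,U)<1\}}|F|^2$ for every open $U\subset X$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\Ric_g\geqslant0$, the Bochner formula \cite[Lemma 4.1]{Fad23} gives
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|F|^2+|\nabla_AF|^2\lesssim|F|^3 .
\end{equation}
Given $x$, let $y$ maximize $(1-d(x,\cdot))^2|F|$ on $B(x,1)$, and put $M=|F|(y)\geqslant|F|(x)$. If the maximum is at most $4$, then $|F|(x)\leqslant4$. Otherwise $|F|\leqslant4M$ on $B(y,M^{-1/2})$, and (G3) gives $M^2\lesssim M^{3/2}\|F\|_2^2$. So $\|F\|_\infty\lesssim1$.

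Split $G$ into its parts on $\{d\leqslant1\}$ and $\{d>1\}$. In each variable they are uniformly bounded in $L^1$ and in $L^4$, respectively. Since $|F|^2$ is bounded in $L^4$ and in $L^1$, \eqref{eq:w} gives $\|w\|_4\lesssim1$. As $w\geqslant3/4$ on $\core$, this proves (i).

For $x\in\core$ and $0<\delta<R_0$, \eqref{eq:w} gives
\[
\tfrac34\leqslant w(x)\lesssim\delta^2+\delta^{-1}\int_{B(x,R_0)}|F|^2+R_0^{-1}.
\]
Taking $\delta$ small and $R_0$ large proves (ii). For (iii), integrate \eqref{eq:bochner} against the square of a cut-off function and use (i).
\end{proof}

\subsection{The charge density}\label{subsec:density}
Fix a smooth positive function $\vartheta$ on $[0,\infty)$, constant near $0$, with $\vartheta(t)=1/t$ for $t\geqslant1/2$. For a monopole of mass $m$ put
\begin{gather*}
\Psi=\vartheta(|\Phi|/m)\,\Phi/m,\qquad \omega=\langle\Psi,F\rangle-\tfrac12\langle\Psi,[\nabla_A\Psi\wedge\nabla_A\Psi]\rangle,\\
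q=d\omega,\qquad \mu=m^{-1}d\langle\Phi,F\rangle=m^{-1}|F|^2\,\mathrm{vol}.
\end{gather*}
None of these changes when we pass to the unit mass scale. Off the core we have $|\Psi|=1$. There $A=A_0+\sigma$, where $\sigma\perp\Psi$ is determined by $[\sigma,\Psi]=\nabla_A\Psi$. The connection $A_0$ preserves $\Psi$ and has curvature $\omega\Psi$. Consequently $q$ is supported in $\core$, and $\int_Xq\in4\pi\mathbb{Z}$ by the Chern--Weil formula on a large sphere. By Lemma \ref{lem:apriori} there is a constant $C_0$ with
\begin{equation}\label{eq:C0}
\int_X|q|\leqslant C_0 .
\end{equation}
For a function $h$ on $X$ we define $I_h(c)=\int_Xh\,q$. The signed density $q$ has compact support, while $\mu$ is positive. The next lemma lets us use both properties.

\begin{lemma}\label{lem:compare}
If $h\geqslant0$ is Lipschitz and $dh\in L^4$, then
\[
\Big|\int_Xh\,\mu-I_h(c)\Big|\lesssim m^{-1/4}\|dh\|_4+m^{-1}\|dh\|_\infty .
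\]
In particular, taking $h=1$, the charge is an integer.
\end{lemma}

\begin{proof}
By scaling we may take $m=1$. Then $\mu-q=d\beta$, where $\beta=\langle\Phi,F\rangle-\omega$ satisfies $|\beta|\lesssim w|F|+|F|^2$. For bounded $h$ we integrate by parts and get
\[
\Big|\int_Xh\,d\beta\Big|\lesssim\|dh\|_4\|w\|_4\|F\|_2+\|dh\|_\infty\|F\|_2^2 .
\]
There is no term at infinity, because the cut-off functions of large balls have $\|d\chi\|_4+\|d\chi\|_\infty\to0$. For general $h$, apply this to $\min(h,n)$ and let $n\to\infty$.
\end{proof}

For a vector field $\xi$ we write $\xi\cdot c=(\iota_\xi F,\iota_\xi\nabla_A\Phi)$ for the covariant Lie derivative of $c$.

\begin{lemma}\label{lem:variation}
Consider a smooth path of monopoles whose cores lie in a fixed compact set. Suppose that at some instant the mass is one, its derivative is $\kappa$, and the velocity of the path is $\xi\cdot c+\kappa(0,\Phi)+b$, up to an infinitesimal gauge transformation. Then, for Lipschitz $h$ with $\xi h$ continuous,
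\[
|\dot I_h+I_{\xi h}|\lesssim\int_{\core}|dh||b| .
\]
\end{lemma}

\begin{proof}
Since $q$ is gauge invariant, we may discard the gauge term. Regard the path as a connection and a section $\Psi$ over $X\times\R$. The formula for $q$ defines a closed $3$-form on $X\times\R$ which vanishes off the cores. It is a universal polynomial in $\Psi$, its covariant derivative and the curvature. Let $J$ be its contraction with the time direction. Then $\dot q=dJ$, and $J$ is supported in $\core$ and depends linearly on $(\dot A,\dot\Psi)$, with bounded coefficients.

The term $\xi\cdot c$ contributes $\iota_\xi q$ to $J$. The term $\kappa(0,\Phi)$ cancels the change of $m$ in the definition of $\Psi$. Hence $|J-\iota_\xi q|\lesssim|b|$, and the claim follows from $\dot I_h=-\int_Xdh\wedge J$.
\end{proof}

\subsection{Compactness}
Fix $k\geqslant1$ from now on. Put $\tau=\log m$ and
\[
\M^\tau=\M_{k,e^\tau}(X),\qquad\M=\bigcup_{\tau\in\R}\M^\tau,\qquad\M^\infty=\M_{k,1}(\R^3).
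\]
Convergence in $\M$ means convergence of the masses, together with $C^\infty_{\rm loc}$ convergence modulo gauge. The radial gauge in the coordinates $x$ is unique up to a constant rotation in $\rm SO(3)$. It follows that these spaces are metrizable and second countable. Define
\[
t_R(c)=\mu\big(X\setminus B(o,R/m)\big)=4\pi k-\mu\big(B(o,R/m)\big),\qquad \U_R=\{c\in\M:t_R(c)<\varepsilon_0\},
\]
and define $\U^\infty_R\subset\M^\infty$ in the same way. The function $t_R$ is continuous, also along blow-ups which converge to a point of $\M^\infty$. The open sets $\U_R$ exhaust $\M$.

\begin{lemma}\label{lem:compact}
\begin{itemize}
\item[(i)] If $t_R(c)\leqslant\varepsilon_0$, then $\core\subset B(o,(R+R_0)/m)$. Conversely, if $\core\subset B(o,R/m)$ with $R\geqslant1$, then $t_{R'}(c)\lesssim R'^{-1/4}$ for $R'\geqslant2R$.
\item[(ii)] Let $c_j\in\M$ satisfy $t_R(c_j)\leqslant\varepsilon_0$. If the masses converge in $(0,\infty)$, then a subsequence converges in $\M$. If they tend to infinity, then a subsequence of the blow-ups converges in $C^\infty_{\rm loc}$, modulo gauge, to a point of $\M^\infty$.
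\end{itemize}
\end{lemma}

\begin{proof}
The first claim in (i) follows from Lemma \ref{lem:apriori}(ii). For the second, apply Lemma \ref{lem:compare} to a function of $r$ which increases linearly from $0$ at $R'/2m$ to $1$ at $R'/m$. In (ii), the curvature bound, Uhlenbeck's theorem \cite{Uhl82} and elliptic regularity give a convergent subsequence. The bound on $\|w\|_4$ identifies the mass of the limit. By (i) no energy is lost, so the charge is $k$.
\end{proof}

\section{The moduli space as a smooth manifold}\label{sec:manifold}

In this section we construct charts on $\M$ using only the estimates above, with no model at infinity. We work in the unit mass scale.

\subsection{Linear estimates}
For a configuration $c$, let $e(c)=\ast F-\nabla_A\Phi$. For a variation $a=(\alpha,\varphi)$ we have $e(c+a)=e(c)+L_ca+a\times a$, where
\[
L_ca=\ast d_A\alpha-\nabla_A\varphi+[\Phi,\alpha],\qquad a\times a=\tfrac12\ast[\alpha\wedge\alpha]-[\alpha,\varphi].
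\]
Infinitesimal gauge transformations act by $d_c\zeta=(\nabla_A\zeta,[\Phi,\zeta])$. The operator
\[
Da=(L_ca,-d_c^\ast a)=(\ast d_A\alpha-\nabla_A\varphi,\,-d_A^\ast\alpha)+[\Phi,a]
\]
is elliptic, and its formal adjoint $D^\ast$ is obtained by changing the sign of $\Phi$. On real forms we have the analogous symmetric operator $D_0(\beta,\psi)=(\ast d\beta-d\psi,-d^\ast\beta)$.

Put $\|a\|_c^2=\|\nabla_Aa\|_2^2+\|[\Phi,a]\|_2^2$. Let $H_c\subset L^6$ be the completion of $C_c^\infty$ in this norm, and let $H_0$ be the corresponding space of real forms. We also use the Banach spaces
\[
W=W_c=H_c\cap L^2,\qquad Y=Y_c=H_c^\ast\cap L^2 .
\]

Define $\core$ and $\Psi$ for any configuration by taking $m=1$. We call $c$ \emph{$K$-bounded} if $|\Phi|$, $|F|$, $|\nabla_A\Phi|$, $\|\nabla_A\Phi\|_2$ and $\mathrm{Vol}(\core)$ are at most $K$. In this subsection constants may depend on $K$. By Lemma \ref{lem:apriori}, a single $K$ serves for all monopoles of mass one and charge $k$.

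Put $a^\perp=a-\langle a,\Psi\rangle\Psi$. Off the core $|a^\perp|\leqslant2|[\Phi,a]|$, and everywhere $|[a,b]|\lesssim|a^\perp||b|+|a||b^\perp|$. Here $[a,b]$ stands for all brackets between components of $a$ and of $b$. The Sobolev and H\"older inequalities give
\begin{equation}\label{eq:bracket}
\|a^\perp\|_p+\|a\|_{L^p(\core)}\lesssim\|a\|_c\quad(2\leqslant p\leqslant6),\qquad\|[a,b]\|_2\lesssim\|a\|_c\|b\|_c .
\end{equation}
In particular $Y$ contains, with bounded inclusions, both $L^2\cap L^{6/5}$ and the $L^2$ sections which are orthogonal to $\Phi$ off the core. For $a\in H_c$ we have $\langle a,\Psi\rangle\in H_0$ and
\begin{equation}\label{eq:long}
D_0\langle a,\Psi\rangle=\langle Da,\Psi\rangle+f=\langle D^\ast a,\Psi\rangle+f,\qquad\|f\|_{6/5}+\|f\|_2\lesssim\|a\|_c .
\end{equation}
Indeed, $f$ is a contraction of $a$ with $\nabla_A\Psi\in L^2\cap L^\infty$, and $\nabla_A\Psi\perp\Psi$ off the core.

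\begin{lemma}\label{lem:weitz}
The operator $D_0:H_0\to L^2$ is an isomorphism, with $\|D_0^{-1}\|\lesssim1$. If $c$ is $K$-bounded, then for compactly supported $a$,
\begin{align}
\|a\|_c^2&\lesssim\|D^\ast a\|_2^2+\int_X|e(c)|\,|[a,a]|,\label{eq:W1}\\
\|a\|_c^2&\lesssim\|Da\|_2^2+\int_X(|F|+|\nabla_A\Phi|)\,|[a,a]|.\label{eq:W2}
\end{align}
\end{lemma}

\begin{proof}
By the Weitzenb\"ock formula, $DD^\ast$ and $D^\ast D$ are both equal to $\nabla_A^\ast\nabla_A-(\mathrm{ad}\,\Phi)^2+\Ric_g$ plus a term of order zero, where $\Ric_g$ acts on the $1$-form component. That term is Clifford multiplication composed with the bracket with $\ast F-\nabla_A\Phi$ for $DD^\ast$, and with $\ast F+\nabla_A\Phi$ for $D^\ast D$. Since $\Ric_g\geqslant0$, we get \eqref{eq:W1} and \eqref{eq:W2}.

In the same way $\|\nabla b\|_2\leqslant\|D_0b\|_2$, so $D_0$ is injective with closed range. If $b\in L^2$ is orthogonal to the range, then $D_0b=0$. Applying the last inequality to cut-offs of $b$ shows that $b$ is parallel, hence zero.
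\end{proof}

We record one consequence. Suppose $f\in L^2\cap H_0^\ast$. By the Riesz theorem there is $b\in L^2$ with $D_0b=f$ and $\|b\|_2\lesssim\|f\|_{H_0^\ast}$. Using cut-offs again we find $b\in H_0$. Thus
\begin{equation}\label{eq:D0}
\|D_0^{-1}f\|_2\lesssim\|f\|_{H_0^\ast}\lesssim\|f\|_{6/5}.
\end{equation}

\begin{proposition}\label{prop:linear}
Let $c$ be $K$-bounded, with $\|e(c)\|_2$ sufficiently small in terms of $K$ and $v$.
\begin{itemize}
\item[(i)] If $a\in L^2$ and $Da\in L^2$, then $a\in H_c$ and $\|a\|_c\lesssim\|Da\|_2+\|a\|_2$.
\item[(ii)] If $a\in H_c$ and $Da\in Y$, then $a\in L^2$ and $\|a\|_2\lesssim\|a\|_c+\|Da\|_Y$.
\item[(iii)] There is a linear map $Q:L^2\to H_c$ with $DQ=1$ and $\|Qf\|_c\lesssim\|f\|_2$. By (ii), it maps $Y$ boundedly to $W$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), apply \eqref{eq:W2} to cut-offs of $a$.

For (ii), note that $\|u\Psi\|_c\lesssim\|\nabla u\|_2$ for $u\in H_0$, because $\nabla_A\Psi\in L^3$. So the right-hand side of \eqref{eq:long} lies in $H_0^\ast$, with norm $\lesssim\|Da\|_Y+\|a\|_c$. Now \eqref{eq:D0} bounds $\langle a,\Psi\rangle$ in $L^2$, and \eqref{eq:bracket} bounds $a^\perp$.

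For (iii), let $a_1=(D_0^{-1}\langle f,\Psi\rangle)\Psi$, so that $\|a_1\|_c\lesssim\|f\|_2$. The remainder $f'=f-Da_1$ is the sum of $f^\perp$ and a term linear in $\nabla_A\Psi$. It is therefore orthogonal to $\Phi$ off the core, and $\|f'\|_Y\lesssim\|f\|_2$. By \eqref{eq:W1}, \eqref{eq:bracket} and the smallness of $e(c)$, we have $\|u\|_c\lesssim\|D^\ast u\|_2$ on $H_c$. So there is a unique $u\in H_c$ with $DD^\ast u=f'$ weakly, and $a_2=D^\ast u$ satisfies $\|a_2\|_2\lesssim\|f\|_2$. By (i), $\|a_2\|_c\lesssim\|f\|_2$. Put $Qf=a_1+a_2$.
\end{proof}

If $c$ is a monopole with $t_R(c)\leqslant\varepsilon_0$, then there is $R'=R'(R)$ such that
\begin{equation}\label{eq:local}
\|a\|_W\lesssim\|Da\|_Y+\|a\|_{L^2(B(o,R'))}\qquad\text{for all }a\in W .
\end{equation}
To see this, choose $R'$ by Lemma \ref{lem:compact}(i) so that $F$ is small in $L^2(X\setminus B(o,R'))$. By \eqref{eq:bracket}, the corresponding part of the integral in \eqref{eq:W2} can be absorbed in the left-hand side. Then use Proposition \ref{prop:linear}(ii).

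\subsection{Slices}
Let $c$ be a monopole of mass one and charge $k$.

\begin{lemma}\label{lem:gauge}
If $d_c\zeta\in L^2$, then $\zeta=s\Phi+\zeta_0$ with $s\in\R$, $\zeta_0\in H_c$ and $|s|+\|\zeta_0\|_c\lesssim\|d_c\zeta\|_2$.
\end{lemma}

\begin{proof}
The core is compact, so $\zeta^\perp\in L^2$, and then $d\langle\zeta,\Psi\rangle\in L^2$. By (G4), $\langle\zeta,\Psi\rangle-s\in L^6$ for some $s$. It follows that $\nabla_A(\zeta^\perp)\in L^2$, so $\zeta^\perp\in L^6$. Since $\Phi-\Psi\in L^6$, the section $\zeta_0=\zeta-s\Phi$ lies in $L^6$, hence in $H_c$. Finally $d_c^\ast d_c\Phi=0$, and so $\|d_c\zeta\|_2^2=4\pi ks^2+\|\zeta_0\|_c^2$.
\end{proof}

Thus the square integrable sections of the form $d_c\zeta$ form a closed subspace of $L^2$. Let $\Pi$ be the orthogonal projection onto it. As $D\Pi a=(0,-d_c^\ast a)$, Proposition \ref{prop:linear}(i) shows that $\Pi$ is bounded on $W$. In order to let the mass vary, we introduce
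\[
E=E_c=W\oplus\R(0,\Psi),\qquad S_c=\ker\Pi\subset E,
\]
where $\Pi$ is extended by zero on the second summand. The coefficient of $(0,\Psi)$ is the change in mass.

\begin{lemma}\label{lem:slice}
Every sufficiently small $a\in E$ determines $a'\in S_c$, depending smoothly on $a$, such that $c+a'$ is gauge equivalent to $c+a$ and $\|a'\|_E\lesssim\|a\|_E$. If $a,a'\in S_c$ are sufficiently small and $c+a$, $c+a'$ are gauge equivalent, then $a=a'$. The smallness required is independent of $c$.
\end{lemma}

\begin{proof}
Let $\mathfrak G=\{\zeta:d_c\zeta\in W\}$, with the norm $\|d_c\zeta\|_W$. By Lemma \ref{lem:gauge} and (G1), $\|\zeta\|_\infty\lesssim\|d_c\zeta\|_W$. Since $W\subset L^4$ and $[\Psi,\zeta]=\vartheta(|\Phi|)[\Phi,\zeta]$, the bracket $\mathfrak G\times E\to W$ is bounded. The gauge transformation $e^\zeta$ takes $c+a$ to $c+a'$, where
\[
a'=e^{-\mathrm{ad}\,\zeta}a+\sum_{n\geqslant0}\frac{(-\mathrm{ad}\,\zeta)^n}{(n+1)!}\,d_c\zeta .
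\]
This is an analytic map $\mathfrak G\times E\to E$ with uniform bounds. The derivative of $\Pi a'$ in $\zeta$ at the origin is the isometry $d_c:\mathfrak G\to\Pi W$. The implicit function theorem gives the first claim.

For the second, gauge equivalent configurations have the same mass. So $a=a_0+s(0,\Psi)$ and $a'=a_0'+s(0,\Psi)$ with $a_0,a_0'\in W$. The gauge transformation $u$ satisfies
\[
d_cu=ua_0'-a_0u-s(0,[\Psi,u]).
\]
The last term is pointwise $\lesssim|s||d_cu|$, so $d_cu\in L^2$. Write $u$ as the sum of a real scalar function and a section of the adjoint bundle. By (G4) and Lemma \ref{lem:gauge}, $u=t+t'\Phi+u_0$ with $t,t'\in\R$ and $|t'|+\|u_0\|_6\lesssim\|d_cu\|_2$. Since $a_0$ and $a_0'$ are $L^2$-orthogonal to $d_cu$,
\[
\|d_cu\|_2^2=\big\langle d_cu,\,(u-t)a_0'-a_0(u-t)-s(0,[\Psi,u])\big\rangle\lesssim(\|a\|_E+\|a'\|_E)\|d_cu\|_2^2 .
\]
Hence $d_cu=0$, so $u=t$ is central and $a=a'$.
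\end{proof}

\subsection{From local to strong convergence}
The next lemma shows that the slices capture all nearby monopoles.

\begin{lemma}\label{lem:strong}
Let $m_j$ be constant or tend to infinity. Let $c_j,c_j'$ be monopoles of charge $k$ for the metric $g_{m_j}$, with masses $1$ and $1+s_j\to1$. Suppose that both sequences converge in $C^\infty_{\rm loc}$ to the same monopole of mass one and charge $k$. Then, after gauge transformations of $c_j'$, we have $c_j'-c_j\in E_{c_j}$ for large $j$, and $\|c_j'-c_j\|_E\to0$.
\end{lemma}

\begin{proof}
We drop the index $j$. No energy is lost in the limit. So the $L^2$ norms of $F$ and $F'$ outside large compact sets are uniformly small, and by Lemma \ref{lem:apriori}(iii) so are those of $\nabla_AF$ and $\nabla_{A'}F'$. The cores lie well inside a fixed coordinate ball $B$.

We first arrange that $\Psi'=\Psi$ outside $B$. On $B_j\setminus B$, where the balls $B_j$ exhaust $X$ slowly, use the smallest rotation taking $\Psi'$ to $\Psi$. Extend it into $B$ by a cut-off. Outside $B_j$, the elements of $\rm SU(2)$ which take $\Psi'$ to $\Psi$ form a circle bundle over $\mathbb{S}^2\times[0,\infty)$, so the section given on the boundary extends. These gauge transformations tend to $1$ in $C^\infty_{\rm loc}$.

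Let $a=c'-c-s(0,\Psi)$ and $(\beta,\psi)=\langle a,\Psi\rangle$. Outside $B$ we have
\[
a^\perp=(\sigma'-\sigma,0),\qquad d\beta=\omega'-\omega,\qquad\psi=|\Phi'|-|\Phi|-s .
\]
In particular $\psi\in H_0$. By \eqref{eq:bog}, $\ast\omega=d|\Phi|+O(|F|^2)$ off the core. So $f=\ast d\beta-d\psi$ is $O(|F|^2+|F'|^2)$ outside $B$. As $f\to0$ in $C^\infty_{\rm loc}$, we conclude that $f\to0$ in $L^2\cap L^{6/5}$.

Put $b_1=(\beta_1,\psi_1)=D_0^{-1}(f,0)$. By \eqref{eq:D0}, $\|b_1\|_2+\|\nabla b_1\|_2\to0$, and $b_1\to0$ in $C^\infty_{\rm loc}$ by elliptic regularity. We have $\ast d(\beta-\beta_1)=d(\psi-\psi_1)$. Thus $\psi-\psi_1\in H_0$ is harmonic, hence zero, and $\beta-\beta_1=d\theta$ for a function $\theta$ with $\theta(o)=0$. Note that $\theta\to0$ in $C^\infty_{\rm loc}$.

Apply the gauge transformation $\exp(-\theta\Psi)$ to $c'$. We still have $a\to0$ in $C^\infty_{\rm loc}$, and now $a=b_1\Psi+(\sigma'-\sigma,0)$ outside $B$. Since $\sigma=\pm|\Phi|^{-2}[\Phi,\nabla_A\Phi]$, and likewise for $\sigma'$, we get there
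\[
|a|+|\nabla_Aa|\lesssim|b_1|+|\nabla b_1|+|F|+|F'|+|\nabla_AF|+|\nabla_{A'}F'| .
\]
Hence $\|a\|_W\to0$.
\end{proof}

\subsection{Charts}

\begin{proposition}\label{prop:charts}
$\M$ is a smooth manifold, each component of which is finite dimensional, and $\tau:\M\to\R$ is a submersion. The tangent space at $c$ is $\{a\in S_c:L_ca=0\}$. The charts are smooth families in $C^\infty_{\rm loc}$.
\end{proposition}

\begin{proof}
The map $a\mapsto L_ca+a\times a$ is smooth from $S_c$ to the $1$-forms in $Y$. Indeed, $L_c$ maps $W$ to $Y$ by integration by parts, products of elements of $W$ lie in $L^2\cap L^{6/5}$, and the terms involving $\Psi$ are orthogonal to $\Phi$ off the core. Its derivative at $0$ has the right inverse $f\mapsto(1-\Pi)Q(f,0)$, which takes values in $S_c\cap W$. Its kernel is finite dimensional by \eqref{eq:local} and Rellich's theorem. So near $0$ its zero set is a finite dimensional manifold on which the mass is a submersion.

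The elements of this zero set solve the elliptic equation $Da=-(a\times a,0)$. By elliptic regularity they form a smooth family in $C^\infty_{\rm loc}$. They have finite energy, and charge $k$ by integrality. The resulting map to $\M$ is injective by Lemma \ref{lem:slice}.

If $c'=c+a$ belongs to this family, then $E_{c'}=E_c$ with equivalent norms. Indeed, $a\in L^4+L^\infty$ gives $W_{c'}=W_c$. Also $\Psi'-\Psi\in W_c$, since off a compact set it is bounded by a multiple of the $W$-component of $a$, and both terms have derivative in $L^2$. Lemmas \ref{lem:strong} and \ref{lem:slice} now show that the map to $\M$ is a homeomorphism onto an open set.

If two such charts overlap, we apply a fixed gauge transformation to one of them so that they share a configuration. They then lie in the same affine Banach space, and the transition map is smooth by Lemma \ref{lem:slice}.
\end{proof}

Any $a\in E_c$ with $L_ca=0$ defines the tangent vector $(1-\Pi)a$, and the derivatives of gauge invariant quantities may be computed using $a$ itself. By Lemma \ref{lem:compact}(i) the cores are locally uniformly bounded on $\M$, so the functions $I_h$ are smooth. From now on let
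\[
h_0=(1+r)^{1/8},\qquad\text{so that }dh_0\in L^4\cap L^\infty .
\]

\begin{lemma}\label{lem:proper}
Let $h$ be a nonnegative Lipschitz function which agrees with $h_0$ outside a compact set. On $\{\tau\geqslant\tau_0\}$, an upper bound for $I_h$ confines the core to a bounded subset of $X$. In particular, $I_h$ is proper on $\{\tau_0\leqslant\tau\leqslant\tau_1\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compare}, $\int h\mu$ is bounded. By Lemma \ref{lem:apriori}(ii), it is at least $\varepsilon_0\inf_{B(x,R_0/m)}h$ for any $x\in\core$. Now use Lemma \ref{lem:compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Smoothness follows from Proposition \ref{prop:charts}. The $L^2$ metric assigns to a tangent vector $a$ the length $\|(1-\Pi)a\|_2$. By Lemma \ref{lem:gauge}, in a chart the operators $d_{c'}$ form a smooth family of injective operators with closed range on $\R\Phi\oplus H_c$. So this metric is smooth. Lemma \ref{lem:variation} gives $|dI_{h_0}(a)|\leqslant C(m)\|a\|_2$. Thus $\M_{k,m}(X)$ carries a proper function with bounded gradient, and is complete.
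\end{proof}

\section{Concentrated monopoles of large mass}\label{sec:large}

Here we identify $\U_R\cap\M^\tau$, for fixed $R$ and large $\tau$, with an open subset of $\M^\infty$.

\subsection{A retraction onto the Euclidean moduli space}
Let $B\subset\R^3$ be the closed unit ball. For a configuration $c$ on $B$, let $\Theta(c)\in L^2(B)/{\rm SO}(3)$ be the class of its representative in radial gauge. On the set where $\rm SO(3)$ acts freely, this quotient is a Hilbert manifold, and $\Theta$ is a smooth gauge invariant function of $c\in C^1(B)$.

\begin{lemma}
$\Theta$ embeds $\M^\infty$ as a submanifold of the free part of $L^2(B)/{\rm SO}(3)$.
\end{lemma}

\begin{proof}
Euclidean monopoles are real analytic in local Coulomb gauges, and hence in the radial gauge on all of $\R^3$. So are the solutions of $Da=0$. In particular $\Theta$ is injective. A constant gauge transformation which fixes $c$ on $B$ fixes it everywhere, and is central by Lemma \ref{lem:gauge}. So the action is free at $c$.

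If a tangent vector $a$ is killed by $d\Theta$, then its representative in radial gauge equals $d_c\zeta$ on $B$ for a constant $\zeta$. By analyticity this holds everywhere. So $a$ is an infinitesimal gauge transformation, and $a=\Pi a=0$.

Finally, suppose $\Theta(c_j)\to\Theta(c)$. By the curvature bound, every subsequence of $c_j$ has a further subsequence converging in $C^\infty_{\rm loc}$ modulo gauge. The limit agrees with $c$ on $B$, hence everywhere. So $c_j\to c$ in $\M^\infty$.
\end{proof}

Choose a tubular neighborhood of $\Theta(\M^\infty)$, with retraction $p$ onto $\M^\infty$. For $c\in\M$ let $\pi(c)\in\M^\infty$ be the value of $p\circ\Theta$ on the blow-up of $c$, whenever this is defined. Then $\pi$ is smooth on an open subset of $\M$. If the blow-ups of $c_j$ converge to $c\in\M^\infty$, then $\pi(c_j)\to c$. By Lemma \ref{lem:compact}, for each $R$ the map $\pi$ is defined on $\{t_R\leqslant\varepsilon_0\}\cap\M^\tau$ when $\tau$ is large.

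\subsection{Existence}

\begin{lemma}\label{lem:graft}
Let $c\in\M^\infty$ and $\tau_j\to\infty$. For large $j$ there are $c_j\in\M^{\tau_j}$ whose blow-ups converge to $c$.
\end{lemma}

\begin{proof}
The transverse components of $c$ and their derivatives decay exponentially \cite[Chapter IV]{JT80}, so $|\Phi|$ is harmonic up to an exponentially small error. It follows that, outside a ball and in a suitable gauge, $c$ differs from the abelian Dirac monopole with $|\Phi|=1-k/|x|$ by a term which is $O(|x|^{-2})$ together with its derivative.

Put $m=e^{\tau_j}$, and let $G_m$ be the Green's function of $g_m$ with pole at the origin. Away from the origin there is an abelian solution of the Bogomolnyi equation for $g_m$ with Higgs field $1-4\pi kG_m$. By (G2), $G_m\to(4\pi|x|)^{-1}$ smoothly on annuli. So, in suitable gauges, these solutions converge on annuli to the Euclidean Dirac monopole. Outside the ball of radius $\rho\geqslant2$, their curvature is bounded by the gradient estimate for harmonic functions. Their energy there is $\lesssim\rho^{-1}$, because $\int_{\{G_m<t\}}|dG_m|^2=t$.

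Use $c$ on $\{|x|\leqslant\rho\}$ and the abelian solution on $\{|x|\geqslant2\rho\}$, and interpolate with a cut-off function. The error has $L^2$ norm $O(\rho^{-1/2})+o(1)$ as $j\to\infty$. Letting $\rho=\rho_j\to\infty$ slowly, we obtain configurations $c_j^0\to c$ which are $K$-bounded for a fixed $K$. They have $\|e(c_j^0)\|_2\to0$, $1-|\Phi_j^0|\in L^6$, and energy tending to $4\pi k$.

Put $a=Q(f,0)$. By Proposition \ref{prop:linear}(iii) and \eqref{eq:bracket}, the map $f\mapsto-e(c_j^0)-a\times a$ is a contraction of a small ball in $L^2$. Its fixed point gives a solution $c_j^0+a_j$ of \eqref{eq:bog} with $\|a_j\|_{c_j^0}\to0$. By elliptic regularity $a_j$ is smooth and tends to zero in $C^\infty_{\rm loc}$. The mass is one since $a_j\in L^6$, and the charge is $k$ by integrality.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:large}
Let $R>0$ and let $\mathcal K\subset\U_R^\infty$ be compact. For all large $\tau$, the map $\pi:\U_R\cap\M^\tau\to\M^\infty$ is a diffeomorphism onto an open set containing $\mathcal K$.
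\end{proposition}

\begin{proof}
In each step we argue by contradiction along a sequence $\tau_j\to\infty$. We work with blow-ups, and use Lemma \ref{lem:compact} to pass to convergent subsequences.

\emph{Injectivity of $\pi$ and of $d\pi$.} Suppose $c_j\neq c_j'$ and $\pi(c_j)=\pi(c_j')$. Then both sequences converge to the same $c\in\M^\infty$. By Lemmas \ref{lem:strong} and \ref{lem:slice}, we may take $c_j'=c_j+a_j$ with $0\neq a_j\in S_{c_j}\cap W$ and $\|a_j\|_W\to0$.

Put $\hat a_j=a_j/\|a_j\|_W$. Since $\|Da_j\|_Y\lesssim\|a_j\|_W^2$, estimate \eqref{eq:local} bounds $\hat a_j$ from below in $L^2$ of a fixed ball. By elliptic regularity, a subsequence converges in $C^\infty_{\rm loc}$ to some $a\in W_c$ with $a\neq0$ and $Da=0$. The relation $\langle\hat a_j,d_{c_j}\Phi_j\rangle_{L^2}=0$ passes to the limit by Lemma \ref{lem:compact}(i). So $\Pi a=0$ by Lemma \ref{lem:gauge}, and $a$ is a nonzero tangent vector to $\M^\infty$.

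On the other hand, $p\Theta(c_j+a_j)=p\Theta(c_j)$ gives $d(p\Theta)_c(a)=0$. This is impossible, since $p\Theta$ is the identity on $\M^\infty$. The same argument, with $\hat a_j$ a unit vector in the kernel of $d\pi$, shows that $d\pi$ is injective.

\emph{Surjectivity of $d\pi$.} Let $c_j\to c$ and $a\in T_c\M^\infty$. If the cut-off functions $\chi_j$ exhaust $\R^3$ slowly enough, then $\|D_j(\chi_ja)\|_2\to0$, where $D_j$ and $Q_j$ are the operators of $c_j$. The section $a_j=\chi_ja-Q_jD_j(\chi_ja)$ lies in $W_{c_j}\cap\ker D_j$ and converges to $a$ in $C^\infty_{\rm loc}$. So $d\pi(a_j)\to a$. Applying this to a basis of $T_c\M^\infty$ shows that $d\pi$ is onto for large $j$.

\emph{The image contains $\mathcal K$.} Suppose $y_j\in\mathcal K$ is not in the image and $y_j\to y$. Let $O$ be a connected open neighborhood of $y$ with compact closure in $\U_R^\infty$. By Lemma \ref{lem:compact} and the continuity of $t_R$, for large $j$ there is no $c\in\M^{\tau_j}$ with $t_R(c)=\varepsilon_0$ and $\pi(c)\in O$. Since $\{t_R\leqslant\varepsilon_0\}\cap\M^{\tau_j}$ is compact, $\pi(\U_R\cap\M^{\tau_j})\cap O$ is closed in $O$. It is open by the preceding steps, and nonempty by Lemma \ref{lem:graft}. So it is all of $O$, a contradiction.
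\end{proof}

\section{Increasing the mass}\label{sec:flow}

We now show that the concentrated monopoles of Section \ref{sec:large} account for the whole moduli space.

\subsection{Approximate dilations}
Let $\xi$ be a compactly supported vector field on $X$, and put
\[
\delta_\xi=|\mathcal L_\xi g-2g|_g .
\]
This bounded function measures the failure of $\xi$ to be a dilation, and it is unchanged by rescaling $g$. Fix a smooth function $\eta:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\[
T_R(c)=\int_X\eta(mr/R)\,\mu,\qquad\text{so that }t_{2R}\leqslant T_R\leqslant t_R .
\]
Since $\mu$ has total mass $4\pi k$, the function $T_R$ is smooth where $2R/m\leqslant r_0$.

\begin{lemma}\label{lem:vector}
At every $c\in\M$ there is a tangent vector $V$ with $d\tau(V)=1$ and the following properties. The constant $C$ depends only on $\xi$, $k$ and $v$.
\begin{itemize}
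\item[(i)] $|dI_h(V)+I_{\xi h}|\leqslant Ce^{-\tau}\|dh\|_\infty$ for every Lipschitz $h$ with $\xi h$ continuous.
\item[(ii)] If $\xi=r\partial_r$ on $B(o,r_0)$ and $2Re^{-\tau}\leqslant r_0$, then $|dT_R(V)|\leqslant C\big(\int_X\delta_\xi^2\,\mu\big)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the unit mass scale. The covariant Lie derivative of $\ast F=\nabla_A\Phi$ gives $L_c(\xi\cdot c)=-(\mathcal L_\xi\ast)F$, and clearly $L_c(0,\Phi)=-\ast F$. On $2$-forms, the star operator of $\lambda^2g$ is $\lambda^{-1}\ast$. Therefore
\[
f:=L_c\big(\xi\cdot c+(0,\Phi)\big)=-(\mathcal L_\xi\ast+\ast)F\qquad\text{satisfies}\qquad|f|\lesssim\delta_\xi|F| .
\]
Put $b=(\alpha,\varphi)=-Q(f,0)$ and $V=\xi\cdot c+(0,\Phi)+b$. Then $L_cV=0$ and
\begin{equation}\label{eq:b}
\|b\|_c^2\lesssim\int_X\delta_\xi^2\,\mu .
\end{equation}
We have $V-(0,\Psi)\in H_c$, and $D(V-(0,\Psi))=(\nabla_A\Psi,-d_c^\ast(\xi\cdot c))$ lies in $Y$. By Proposition \ref{prop:linear}(ii), $V-(0,\Psi)\in W$. So $V$ is a tangent vector with $d\tau(V)=1$.

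Part (i) follows from Lemma \ref{lem:variation}. Indeed, $\int_\core|b|\lesssim\|b\|_c$, and passing to the unit mass scale divides $|dh|$ by $e^\tau$.

For (ii), the variation of $F$ along $V$ is $\mathcal L_\xi F+d_A\alpha$, and $\mu=m^{-1}\langle F\wedge\ast F\rangle$. Hence
\[
\dot\mu=\mathcal L_\xi\mu+\langle F\wedge f\rangle+2\langle d_A\alpha\wedge\ast F\rangle .
\]
The function $\eta(e^\tau r/R)$ is annihilated by $\partial_\tau-\xi$. So the contribution of $\mathcal L_\xi\mu$ to $dT_R(V)$ cancels the variation of this function. What remains is $\lesssim\|F\|_2(\|f\|_2+\|b\|_c)$, and we conclude by \eqref{eq:b}.
\end{proof}

\subsection{The concentrating flow}

\begin{proposition}\label{prop:flow}
Let $\tau_0\in\R$ and $R>0$. There are $R'$ and a vector field $V$ on $\{\tau\geqslant\tau_0\}\subset\M$, smooth except for a jump along one level set of $\tau$, with $d\tau(V)=1$ and the following properties.
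\begin{itemize}
\item[(i)] The flow of $V$ defines diffeomorphisms $\mathcal T_s^\tau:\M^s\to\M^\tau$ for all $\tau\geqslant s\geqslant\tau_0$.
\item[(ii)] $\mathcal T_s^\tau(\U_R\cap\M^s)\subset\U_{R'}$ for all $\tau\geqslant s\geqslant\tau_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We twice use the following observation. Finitely many inequalities of the type in Lemma \ref{lem:vector}, made strict by enlarging the constants, are open and convex conditions on tangent vectors with $d\tau(V)=1$. By a partition of unity, they are satisfied by a smooth vector field. Constants in this proof may depend on the choices already made, but not on the trajectory.

\emph{Step 1: increasing the mass.} Take $\xi=0$. We get a smooth field $V_1$ with $|dI_{h_0}(V_1)|\leqslant Ce^{-\tau}$. By Lemma \ref{lem:proper}, its flow exists in both directions over every bounded interval of $\tau$.

On $\U_R\cap\{\tau\geqslant\tau_0\}$ the cores are uniformly bounded, and hence so is $I_{h_0}$, by \eqref{eq:C0}. Since $e^{-\tau}$ is integrable, $I_{h_0}$ is uniformly bounded along all forward trajectories starting in this set. So there is $\Lambda\geqslant r_0^2$ such that along these trajectories
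\begin{equation}\label{eq:conf}
\core\subset\{|x|^2\leqslant\Lambda\}.
\end{equation}

\emph{Step 2: the second vector field.} Let $\Lambda'\geqslant\Lambda$ satisfy $\varepsilon_0(\Lambda'-1)\geqslant C_0\Lambda+2$. We choose:
\begin{itemize}
\item a smooth nondecreasing function $h_1$ of $|x|^2$, equal to $|x|^2$ on $\{|x|^2\leqslant\Lambda'\}$ and constant near infinity;
\item a compactly supported nonnegative multiple $\xi$ of the Euler field $\sum x^i\partial_i$, equal to that field on $\{|x|^2\leqslant\Lambda'\}$;
\item a function $h_2=\max(h_0,\mathrm{const})$ which is constant near the support of $\xi$.
\end{itemize}
Then $\xi h_1\geqslant0$ and $\xi h_2=0$. Since $x$ are normal coordinates near $o$, we have $\xi=r\partial_r$ and $\delta_\xi=O(r^2)$ there. It follows that $\delta_\xi^2\leqslant Ch_1$ on all of $X$.

For any $R_1>0$ we thus obtain a smooth field $V_2$ with $d\tau(V_2)=1$ and
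\begin{gather}
|dI_{h_1}(V_2)+I_{\xi h_1}|\leqslant C_1e^{-\tau},\qquad|dI_{h_2}(V_2)|\leqslant C_1e^{-\tau},\label{eq:V2a}\\
|dT_{R_1}(V_2)|\leqslant C_1\Big(\int_Xh_1\mu\Big)^{1/2}\qquad\text{where }2R_1e^{-\tau}\leqslant r_0 .\label{eq:V2b}
\end{gather}
The constant $C_1$ does not depend on $R_1$, which will be chosen last. By the second inequality in \eqref{eq:V2a} and Lemma \ref{lem:proper}, the flow of $V_2$ exists in both directions over bounded intervals of $\tau$.

We take $V=V_1$ for $\tau\leqslant\tau'$ and $V=V_2$ for $\tau\geqslant\tau'$, with $\tau'$ chosen in Step 3. This gives (i). A trajectory as in (ii) begins to follow $V_2$ either at time $\tau'$, or at a later time from a point of $\U_R$. In both cases \eqref{eq:conf} holds at that moment.

\emph{Step 3: the energy concentrates at $o$.} At that moment $I_{h_1}\leqslant C_0\Lambda$, by \eqref{eq:C0}. As $\xi h_1\geqslant0$, Lemma \ref{lem:compare} gives $I_{\xi h_1}\geqslant-Ce^{-\tau/4}$. So $\dot I_{h_1}\leqslant Ce^{-\tau/4}$ along the flow of $V_2$. If $\tau'$ is large enough, then Lemma \ref{lem:compare} shows that
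\[
\int_Xh_1\mu\leqslant C_0\Lambda+2
\]
at all later times. We also take $\tau'$ so large that $h_1$ varies by at most $1$ on balls of radius $R_0e^{-\tau'}$. A point of the core with $|x|^2>\Lambda'$ would give $\int h_1\mu>\varepsilon_0(\Lambda'-1)$, by Lemma \ref{lem:apriori}(ii). So the core stays in $\{|x|^2\leqslant\Lambda'\}$.

On this set $\xi h_1=2h_1$, and $q$ is supported in the core. Hence \eqref{eq:V2a} becomes
\[
\dot I_{h_1}\leqslant-2I_{h_1}+C_1e^{-\tau}.
\]
It follows that $e^\tau I_{h_1}$ never exceeds the larger of $C_1$ and its initial value. For trajectories which begin to follow $V_2$ at time $\tau'$, the initial value is at most $e^{\tau'}C_0\Lambda$. For those starting later in $\U_R$ it is also uniformly bounded, since then $I_{h_1}\leqslant Ce^{-2\tau}$ by Lemma \ref{lem:compact}(i). Using Lemma \ref{lem:compare} once more, we obtain for all our trajectories
\begin{equation}\label{eq:decay}
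\int_Xh_1\mu\leqslant C_2e^{-\tau/4}\qquad(\tau\geqslant\tau').
\end{equation}
Neither $\tau'$ nor $C_2$ depends on $R_1$.

\emph{Step 4: the concentration takes place at scale $1/m$.} Let $\tau''\geqslant\tau'$ be large and put $R_1=r_0e^{\tau''}/2$. By \eqref{eq:V2b} and \eqref{eq:decay}, the total variation of $T_{R_1}$ along a trajectory after time $\tau''$ is at most $Ce^{-\tau''/8}$.

If the trajectory starts before time $\tau''$, then at time $\tau''$ we have
\[
T_{R_1}\leqslant\mu(\{r\geqslant r_0/2\})\leqslant Ce^{-\tau''/4},
\]
by \eqref{eq:decay}. If it starts later, then initially $T_{R_1}\leqslant t_{R_1}\leqslant CR_1^{-1/4}$, by Lemma \ref{lem:compact}(i). So we can fix $\tau''$ such that $t_{2R_1}\leqslant T_{R_1}<\varepsilon_0$ along all our trajectories for $\tau\geqslant\tau''$.

For $\tau\leqslant\tau''$, the cores lie in $\{|x|^2\leqslant\Lambda'\}$ and the mass is bounded. So Lemma \ref{lem:compact}(i) provides $R'\geqslant2R_1$ for which (ii) holds at all times.
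\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\tau_0=\log m$. By \eqref{eq:donaldson} it suffices to find a diffeomorphism $\M^\infty\to\M^{\tau_0}$. Choose an exhaustion $\emptyset=Z_0\subset Z_1\subset\cdots$ of $\M^{\tau_0}$ by compact sets.

We construct increasing sequences $\tau_j$ and $R_j$, an exhaustion of $\M^\infty$ by compact smooth domains $\mathcal K_j$, and diffeomorphisms $\Gamma_j:\M^{\tau_0}\to\M^{\tau_j}$. We require that the conclusion of Proposition \ref{prop:large} hold for $(R_j,\mathcal K_j)$ and all $\tau\geqslant\tau_j$. The inverse of $\pi$ then gives embeddings $\iota_\tau:\mathcal K_j\to\U_{R_j}\cap\M^\tau$, which depend smoothly on $\tau\geqslant\tau_j$. Put
\[
e_j=\Gamma_j^{-1}\circ\iota_{\tau_j}:\mathcal K_j\to\M^{\tau_0}.
\]
We further require:
\begin{itemize}
\item[(a)] $Z_j\subset e_j(\mathcal K_j)$;
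\item[(b)] $e_{j+1}^{-1}\circ e_j$ is defined, and is isotopic to the inclusion through embeddings $\mathcal K_j\to\mathrm{int}\,\mathcal K_{j+1}$.
\end{itemize}

We start with $\mathcal K_0=\emptyset$, $R_0'=0$ in place of $R_j$, and $\Gamma_0=\mathrm{id}$, so that there is nothing to check at stage $0$. Given stage $j$, choose $R\geqslant R_j$ with $\Gamma_j(Z_{j+1})\subset\U_R$. Proposition \ref{prop:flow}, applied to $\tau_j$ and $R$, gives a flow $\mathcal T$ and a number $R'\geqslant R$.

Choose $\mathcal K_{j+1}$ so that its interior contains $\mathcal K_j$ and the compact subset $\{t_{R'+j}\leqslant\varepsilon_0\}$ of $\M^\infty$. Choose $R_{j+1}\geqslant R'$ with $\mathcal K_{j+1}\subset\U^\infty_{R_{j+1}}$. Then choose $\tau_{j+1}>\tau_j$ so large that Proposition \ref{prop:large} applies from $\tau_{j+1}$ on, and that
\[
\pi(\U_{R'}\cap\M^{\tau_{j+1}})\subset\mathrm{int}\,\mathcal K_{j+1};
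\]
this is possible by Lemma \ref{lem:compact}(ii). As $\pi$ is injective, $\U_{R'}\cap\M^{\tau_{j+1}}$ is contained in $\iota_{\tau_{j+1}}(\mathcal K_{j+1})$. Put $\Gamma_{j+1}=\mathcal T_{\tau_j}^{\tau_{j+1}}\circ\Gamma_j$. Then (a) holds for $j+1$. Moreover, by Proposition \ref{prop:flow}(ii), the maps
\[
\pi\circ\mathcal T_s^{\tau_{j+1}}\circ\iota_s:\mathcal K_j\to\mathrm{int}\,\mathcal K_{j+1},\qquad\tau_j\leqslant s\leqslant\tau_{j+1},
\]
are well defined embeddings. They form a piecewise smooth isotopy from $e_{j+1}^{-1}\circ e_j$ to the inclusion. This proves (b) and completes the induction.

By the isotopy extension theorem \cite[Chapter 8]{Hir76}, there are diffeomorphisms $\psi_j$ of $\M^\infty$, supported in $\mathrm{int}\,\mathcal K_{j+1}$ and isotopic there to the identity, with $e_{j+1}\circ\psi_j=e_j$ on $\mathcal K_j$. The embeddings
\[
\tilde e_j=e_j\circ\psi_{j-1}\circ\cdots\circ\psi_0:\mathcal K_j\to\M^{\tau_0}
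\]
have the same images as the $e_j$, and $\tilde e_{j+1}=\tilde e_j$ on $\mathcal K_j$. Their union $\tilde e:\M^\infty\to\M^{\tau_0}$ is an injective local diffeomorphism, and it is onto by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Framings form a circle bundle over all of $\M$. Over a compact family, it is isomorphic to the bundle of unit vectors of $\Phi^\perp$ at any point outside a coordinate ball containing all the cores.

The map $\tilde e_j$ is homotopic in $\M$ to $\iota_\tau$ for every $\tau\geqslant\tau_j$. As $\tau\to\infty$, the blow-up of $\iota_\tau(c)$ converges to $c$, uniformly for $c\in\mathcal K_j$. Evaluating the blow-ups at a fixed distant point, we see that over $\mathcal K_j$ the pullback of the framing bundle by $\tilde e$ is isomorphic to the Euclidean framing bundle. By \eqref{eq:donaldson}, $\M^\infty$ has finite homotopy type. So the two bundles have the same Euler class on $\M^\infty$, and are isomorphic. The total space of the Euclidean bundle is $\Rat_k$, by Donaldson's theorem.
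\end{proof}

\subsection{Asymptotically conical metrics}\label{subsec:AC}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Constants may now depend on $(X,g)$, but not on $m\geqslant1$. Properties (G1)--(G4) and \eqref{eq:w} hold on AC manifolds with one end \cite[\S\S2--3]{Fad23}, uniformly for the metrics $m^2g$. In the unit mass scale $|\Ric_g|\lesssim m^{-2}$. So \eqref{eq:bochner} acquires a term $C|F|^2$, which does not affect the proof of Lemma \ref{lem:apriori}, and the gradient estimate in Lemma \ref{lem:graft} remains valid on unit balls. The only other use of $\Ric_g\geqslant0$ was in Lemma \ref{lem:weitz}, and the identification of $\M^{\tau_0}$ involves only masses $m\geqslant e^{\tau_0}$. It therefore suffices to prove Lemma \ref{lem:weitz} for $m\geqslant m_0(K)$.

The statement about $D_0$ is scale invariant. By Hardy's inequality, $H_0$ is the weighted Sobolev space of rate $-1/2$. By \cite{LM85}, $D_0:H_0\to L^2$ is Fredholm provided that $D_0(\beta,\psi)=0$ has no nonzero solution on the cone which is homogeneous of a rate $\gamma$ with $\mathrm{Re}\,\gamma=-1/2$. For such a solution $\psi$ is harmonic and $\gamma(\gamma+1)<0$, so $\psi=0$. Then $\beta=du$ for a homogeneous harmonic function $u$ of rate $\gamma+1$. This forces $3/4$ to be an eigenvalue of the link, which we have excluded.

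If $(\beta,\psi)\in H_0$ lies in the kernel on $X$, then again $\psi=0$ and $\beta=du$, where $u$ is harmonic and $u=O(r^{1/2})$. Since $\lambda_1>3/4$, the Laplacian has no indicial root in $(0,1/2]$. So $u$ is bounded, and it is constant by the Liouville property \cite[\S2.1]{Fad23}. An element of the cokernel is an $L^2$ solution of $D_0b=0$. It lies in $H_0$ by the Weitzenb\"ock formula, and hence vanishes. Thus $D_0$ is an isomorphism.

Now let $a$ be compactly supported. By \eqref{eq:long} and \eqref{eq:D0}, we can write $\langle a,\Psi\rangle=b_1+b_2$ with $\|\nabla b_1\|_2\lesssim\|Da\|_2$ and $\|b_2\|_2\lesssim\|a\|_c$. The Ricci curvature decays quadratically, so Hardy's inequality gives the scale invariant bound $\int|\Ric_g||b_1|^2\lesssim\|\nabla b_1\|_2^2$. Using $|\Ric_g|\lesssim m^{-2}$ for $b_2$ and $a^\perp$, we obtain
\[
\int_X|\Ric_g||a|^2\lesssim\|Da\|_2^2+m^{-2}\|a\|_c^2 .
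\]
The same holds with $D^\ast$ in place of $D$. Inserting these bounds in the Weitzenb\"ock formulas gives \eqref{eq:W1} and \eqref{eq:W2} for large $m$.
\end{proof}

\begin{thebibliography}{Flo95b}

\bibitem[Ati87]{Ati87} M. F. Atiyah, \emph{Magnetic monopoles in hyperbolic spaces}, Vector bundles on algebraic varieties (Bombay, 1984), Tata Institute, 1987.

\bibitem[AH88]{AH88} M. F. Atiyah and N. J. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem[Bro61]{Bro61} M. Brown, \emph{The monotone union of open $n$-cells is an open $n$-cell}, Proc. Amer. Math. Soc. \textbf{12} (1961).

\bibitem[Don84]{Don84} S. K. Donaldson, \emph{Nahm's equations and the classification of monopoles}, Comm. Math. Phys. \textbf{96} (1984).

\bibitem[Ern95]{Ern95} K. D. Ernst, \emph{The ends of the monopole moduli space over $\R^3\#$(homology sphere), I and II}, The Floer memorial volume, Birkh\"auser, 1995.

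\bibitem[Fad23]{Fad23} D. Fadel, \emph{Asymptotics of finite energy monopoles on AC $3$-manifolds}, J. Geom. Anal. \textbf{33} (2023).

\bibitem[Fad26]{Fad26} D. Fadel, \emph{The large mass limit of monopoles: abelian limits and Dirac singularities}, arXiv:2607.29667.

\bibitem[FO19]{FO19} D. Fadel and G. Oliveira, \emph{The limit of large mass monopoles}, Proc. Lond. Math. Soc. \textbf{119} (2019).

\bibitem[Flo95a]{Flo95a} A. Floer, \emph{The configuration space of Yang--Mills--Higgs theory on asymptotically flat manifolds}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Flo95b]{Flo95b} A. Floer, \emph{Monopoles on asymptotically flat manifolds}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Gro84]{Gro84} D. Groisser, \emph{Integrality of the monopole number in $\rm SU(2)$ Yang--Mills--Higgs theory on $\R^3$}, Comm. Math. Phys. \textbf{93} (1984).

\bibitem[Hir76]{Hir76} M. W. Hirsch, \emph{Differential topology}, Springer, 1976.

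\bibitem[tH74]{tH74} G. 't Hooft, \emph{Magnetic monopoles in unified gauge theories}, Nuclear Phys. B \textbf{79} (1974).

\bibitem[Hur85]{Hur85} J. Hurtubise, \emph{Monopoles and rational maps: a note on a theorem of Donaldson}, Comm. Math. Phys. \textbf{100} (1985).

\bibitem[JT80]{JT80} A. Jaffe and C. H. Taubes, \emph{Vortices and monopoles}, Birkh\"auser, 1980.

\bibitem[Jar98]{Jar98} S. Jarvis, \emph{Euclidean monopoles and rational maps}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[Kot15]{Kot15} C. Kottke, \emph{Dimension of monopoles on asymptotically conic $3$-manifolds}, Bull. Lond. Math. Soc. \textbf{47} (2015).

\bibitem[Li12]{Li12} P. Li, \emph{Geometric analysis}, Cambridge University Press, 2012.

\bibitem[Liu13]{Liu13} G. Liu, \emph{$3$-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013).

\bibitem[LM85]{LM85} R. B. Lockhart and R. C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12} (1985).

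\bibitem[Nak93]{Nak93} H. Nakajima, \emph{Monopoles and Nahm's equations}, Einstein metrics and Yang--Mills connections, Dekker, 1993.

\bibitem[Oli14]{Oli14} G. Oliveira, \emph{Monopoles in higher dimensions}, Ph.D. thesis, Imperial College London, 2014.

\bibitem[Oli16]{Oli16} G. Oliveira, \emph{Monopoles on AC $3$-manifolds}, J. Lond. Math. Soc. \textbf{93} (2016).

\bibitem[SY82]{SY82} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Seminar on Differential Geometry, Princeton University Press, 1982.

\bibitem[Seg79]{Seg79} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979).

\bibitem[Tau82]{Tau82} C. H. Taubes, \emph{The existence of a non-minimal solution to the $\rm SU(2)$ Yang--Mills--Higgs equations on $\R^3$, I and II}, Comm. Math. Phys. \textbf{86} (1982).

\bibitem[Tau83]{Tau83} C. H. Taubes, \emph{Stability in Yang--Mills theories}, Comm. Math. Phys. \textbf{91} (1983).

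\bibitem[Tau85]{Tau85} C. H. Taubes, \emph{Min-max theory for the Yang--Mills--Higgs equations}, Comm. Math. Phys. \textbf{97} (1985).

\bibitem[Uhl82]{Uhl82} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem[Zhu93]{Zhu93} S.-H. Zhu, \emph{A finiteness theorem for Ricci curvature in dimension three}, J. Differential Geom. \textbf{37} (1993).

\end{thebibliography}

\end{document}
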